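# Stratifying representations of finite supergroup schemes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Benson, Iyengar and Krause classified the localising tensor ideals of the module category of a finite group. We prove the same classification for every finite supergroup scheme over every field. In odd characteristic it was known for group schemes and for unipotent supergroup schemes; the general case was open even for finite dimensional modules. We deduce the tensor product formula, the Balmer spectrum and the telescope conjecture in this setting, and a classification over any commutative noetherian ring of coefficients.

## 1. Introduction

A *finite supergroup scheme* $G$ over a field $k$ is given by its group algebra $kG$, a finite dimensional cocommutative Hopf superalgebra. Examples are finite groups, finite group schemes, restricted Lie superalgebras, and the Frobenius kernels of $GL(m|n)$, $OSp(m|2n)$ and $Q(n)$.

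Let $\operatorname{Mod}G$ be the category of all $\mathbb Z/2$-graded $kG$-modules and even maps. Let $\Pi=-\otimes\Pi k$ be parity change; every tensor ideal is closed under $\Pi$. Put
$$\mathsf T(G)=\mathsf K(\operatorname{Inj}G),\qquad R(G)=\bigoplus_{n\ge0}\operatorname{Ext}^{2n}_{\operatorname{Mod}G}(k,k).$$
We write $\operatorname{Spec}$ for the set of homogeneous primes. The commutative ring $R(G)$ contains the square of every bihomogeneous element of $H^{*,*}(G,k)$, so the two rings have the same spectrum.

### Previous results

Benson, Iyengar and Krause [BIK2] proved that for a finite group the localising tensor ideals of $\operatorname{StMod}G$ correspond to the subsets of $\operatorname{Proj}R(G)$. The best extensions known for group algebras are the following.

* Benson, Iyengar, Krause and Pevtsova proved it for finite group schemes [BIKP1].
* The same authors proved it for **unipotent** finite supergroup schemes in odd characteristic [BIKP4]. This builds on [BIKP2, BIKP3] and on work of Drupieski and Kujawa.
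* With Barthel, they proved it for finite flat group schemes over a commutative noetherian ring [BBIKP], following [Bar, BIKP5].

For general finite supergroup schemes, even the classification of thick tensor ideals of finite dimensional modules was open. It is a case of a conjecture of Nakano, Vashaw and Yakimov [NVY]. In November 2026, Sherman [Sh, §2] listed the known symmetric cases as characteristic zero, finite group schemes, and unipotent finite supergroup schemes. Drupieski and Kujawa [DK, Introduction] describe the obstacle: the classical reduction to unipotent groups uses the geometry of Borel subgroups of $GL_n$, and no super version of that argument was available.

### New results

**Theorem A.** *Let $G$ be any finite supergroup scheme over any field. Then $\mathsf T(G)$ is stratified by $R(G)$. Thus cohomological support gives a bijection between the localising tensor ideals of $\mathsf T(G)$ and the subsets of $\operatorname{Spec}R(G)$. It also gives bijections between*

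1. *non-zero localising subcategories of $\operatorname{Mod}G$ closed under tensoring with simple modules;*
2. *localising tensor ideals of $\operatorname{StMod}G$;*
3. *subsets of $\operatorname{Proj}R(G)$.*

Now let $\mathcal G$ be a finite flat supergroup scheme over a commutative noetherian ring $\mathcal O$. This means a cocommutative Hopf superalgebra that is finitely generated and projective over $\mathcal O$. Let $\mathsf T(\mathcal G)$ be the Ind-completion of the derived $\infty$-category of those complexes of $\mathcal G$-modules that are perfect over $\mathcal O$. Over a field this is $\mathsf K(\operatorname{Inj}\mathcal G)$. Write $\mathcal G_x$ for the fibre over the residue field $\kappa(x)$.

**Theorem B.** *Fibrewise support gives a bijection between the localising tensor ideals of $\mathsf T(\mathcal G)$ and the subsets of $\coprod_{x\in\operatorname{Spec}\mathcal O}\operatorname{Spec}R(\mathcal G_x)$.*

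For a group scheme this is the classification of [BBIKP]. That paper also identifies the disjoint union with $\operatorname{Spec}H^*(\mathcal G,\mathcal O)$. For supergroup schemes we claim neither this identification nor finite generation of cohomology over $\mathcal O$.

Section 6 gives consequences of Theorem A. They include the tensor product formula, the Balmer spectrum, and stratification for all finite dimensional triangular Hopf algebras over an algebraically closed field of odd characteristic.

### Method

We do not reduce to unipotent groups, and we do not use the unipotent case. The proof has three steps.

* Stratification follows once vanishing of the internal Hom is *symmetric* in its two arguments (§3). This replaces Quillen stratification.
* Suppose that $kG$ is obtained from its even subgroup by adjoining an odd square root of a central primitive element $z$. Adjoining instead an even $p$-th root of $z$ gives an ordinary finite group scheme, and stratification can be transferred from it (§4).
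* A Koszul complex reduces the general case to subgroups of this form, which are built from stabilisers of odd vectors (§5).

## 2. Background

Write $\mathsf T=\mathsf T(G)$ and $R=R(G)$. The category $\mathsf T$ is compactly generated, and its compact objects form $\mathsf D^b(\operatorname{mod}G)$ [Kr]. As for finite groups [BK], it is tensor triangulated under $\otimes_k$. The unit $\mathbb 1$ is an injective resolution of $k$, and compact objects are dualisable. The internal Hom is $[X,Y]=\operatorname{Hom}_k(X,Y)$. The acyclic complexes form a tensor ideal equivalent to $\operatorname{StMod}G$.

Put $H^*(X)=\operatorname{Hom}^*(\mathbb 1,X)$. We have $[X,Y]=0$ if and only if $\operatorname{Hom}^*(X\otimes C,Y)=0$ for a compact generator $C$.

An object $X\in\mathsf T$ can be tensored with any complex of modules. Since $X\cong X\otimes\mathbb 1$, the functor $X\otimes-$ sends quasi-isomorphisms of bounded below complexes to isomorphisms in $\mathsf T$.

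**Finite generation** [FS, Dr]. The algebra $R$ is finitely generated, and $\operatorname{Hom}^*(C,D)$ is a finitely generated $R$-module for compact $C,D$. For characteristic zero see also Remark 5.2.

**Support** [BIK1; BIK2, §3]. For $\mathfrak p\in\operatorname{Spec}R$ there is a functor $\Gamma_{\mathfrak p}=\Gamma_{\mathfrak p}\mathbb 1\otimes-$. One sets $\operatorname{supp}X=\{\mathfrak p:\Gamma_{\mathfrak p}X\neq0\}$. We use the following facts.

* **(S1)** Only the zero object has empty support. The category $\Gamma_{\mathfrak p}\mathsf T=\{X:\operatorname{supp}X\subseteq\{\mathfrak p\}\}$ is a non-zero localising tensor ideal. It consists of the $X$ such that $\operatorname{Hom}^*(C,X)$ is $\mathfrak p$-local and $\mathfrak p$-torsion for all compact $C$, or equivalently for a compact generator.
* **(S2)** If $X\in\Gamma_{\mathfrak p}\mathsf T$, $Y\in\Gamma_{\mathfrak q}\mathsf T$ and $\mathfrak p\not\subseteq\mathfrak q$, then $[X,Y]=0$.
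* **(S3)** The localising tensor ideal $\Gamma_{\mathfrak p}\mathsf T$ is minimal if and only if $[X,Y]\ne0$ for all non-zero $X,Y$ in it [BIK2, Lemma 3.9].
* **(S4)** One calls $\mathsf T$ *stratified* if every $\Gamma_{\mathfrak p}\mathsf T$ is minimal. Support is then a bijection from localising tensor ideals to subsets of $\operatorname{Spec}R$ [BIK2, Theorem 3.8].

The irrelevant ideal $R_+$ is treated as for finite groups. The category $\Gamma_{R_+}\mathsf T$ is generated by Koszul objects $C/\!\!/R_+$ with $C$ compact. These have finite dimensional total Ext into each simple module, so they are bounded complexes of projectives. Hence $\Gamma_{R_+}\mathsf T$ is generated by the projective modules, and its right orthogonal is $\operatorname{StMod}G$. A non-zero $X\in\Gamma_{R_+}\mathsf T$ is therefore not acyclic, so $X\otimes kG$ is a non-zero sum of shifted free modules. Thus $\Gamma_{R_+}\mathsf T$ is minimal.

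Our main external input is [BIKP1, Theorem 10.1]. Together with the preceding paragraph, it gives the following.

**Theorem 2.1.** *For a finite group scheme $L$ over a field, the homotopy category $\mathsf T_0(L)$ of complexes of ungraded injective $kL$-modules is stratified by $R(L)=H^{\mathrm{ev}}(L,k)$.*

Regarding $L$ as a supergroup scheme gives $\mathsf T(L)=\mathsf T_0(L)\times\Pi\mathsf T_0(L)$, which is then stratified too.

In characteristic $2$ there are no signs, and a $\mathbb Z/2$-grading is an action of $\mu_2$. Hence $\mathsf T(G)=\mathsf T_0(G\rtimes\mu_2)$, and Theorem 2.1 applies. **In §§3–5 we assume $\operatorname{char}k\ne2$.**

**Structure of $kG$** [Ma]. Let $G_0$ be the largest purely even subgroup scheme, and let $V$ be the space of odd primitive elements of $kG$. Then $G_0$ acts on $V$ by conjugation, and $kG_0$ contains all even primitive elements. If $v_1,\dots,v_n$ is a basis of $V$, the products $v_{i_1}\cdots v_{i_r}$ with $i_1<\dots<i_r$ form a basis of $kG$ as a left $kG_0$-module.

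Let $G'$ be a subgroup of $G$. Then $kG$ is projective over $kG'$, by [NZ] applied to the bosonisations. So restriction preserves injectives. Its right adjoint is
$$\operatorname{Coind}_{G'}^GN=\operatorname{Hom}_{kG'}(kG,N),\qquad (b\phi)(a)=\phi(ab).$$
Here we take all linear maps with $\phi(ca)=c\phi(a)$ for $c\in kG'$, graded by parity, so no signs occur. There is a natural isomorphism
$$M\otimes\operatorname{Coind}N\cong\operatorname{Coind}(M{\downarrow}\otimes N).\tag{2.1}$$
It holds for finite dimensional $M$ by duality, and then for all $M$ by taking filtered unions.

## 3. A criterion for minimality, and descent

The first lemma uses the objects $T(I)$ of Benson and Krause; see [BIK2, §11].

**Lemma 3.1.** *Suppose that $[X,Y]=0$ implies $[Y,X]=0$ for all $X,Y\in\Gamma_{\mathfrak p}\mathsf T$. Then $\Gamma_{\mathfrak p}\mathsf T$ is minimal.*

*Proof.* Let $I$ be the graded injective hull of $R/\mathfrak p$. Brown representability gives $E\in\mathsf T$ with
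$$\operatorname{Hom}^*(-,E)\cong\operatorname{Hom}^*_R(H^*(-),I).$$
We need three properties of $E$.

First, $H^*(C)$ is finitely generated for compact $C$, so $\operatorname{Hom}^*(C,E)$ is $\mathfrak p$-local and $\mathfrak p$-torsion. Thus $E\in\Gamma_{\mathfrak p}\mathsf T$.

Second, $H^*(E)\cong I$, and $\operatorname{End}(E)\cong\operatorname{End}_R(I)$ is a local ring. Thus $E$ is indecomposable.

Third, let $0\neq X\in\Gamma_{\mathfrak p}\mathsf T$. For some compact $C$, the module $H^*(X\otimes C)$ is non-zero and $\mathfrak p$-local, so it maps non-trivially to a shift of $I$. Thus $[X,E]\neq0$.

Now let $X,Y\in\Gamma_{\mathfrak p}\mathsf T$ with $X\ne0$ and $[X,Y]=0$. Let $\mathsf L=\operatorname{Loc}^\otimes(X)$ be the localising tensor ideal generated by $X$. Bousfield localisation, as in the proof of [BIK2, Lemma 3.9], gives a triangle
$$E'\to E\to E''\to\Sigma E',\qquad E'\in\mathsf L,\quad E''\in\mathsf L^\perp .$$
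All its terms lie in $\Gamma_{\mathfrak p}\mathsf T$. Since $[E',E'']=0$, the hypothesis gives $[E'',E']=0$, so the triangle splits. Also $E'\ne0$, because $[X,E]\ne0=[X,E'']$. Therefore $E\cong E'\in\mathsf L$.

It follows that $[E,Y]=0$. Hence $[Y,E]=0$, and so $Y=0$. Now apply (S3). ∎

Let $\mathsf T'$ be another category of the form $\mathsf T(G')$ or $\mathsf T_0(L')$, with cohomology ring $R'$. Let $\varphi\colon R\to R'$ be a finite homomorphism of graded rings. Say that $X'\in\mathsf T'$ *lies over* $\mathfrak p$ if $\operatorname{Hom}^*(C',X')$ is $\mathfrak p$-local and $\mathfrak p$-torsion as an $R$-module, for a compact generator $C'$.

**Lemma 3.2.** *Suppose that $\Gamma_{\mathfrak q}\mathsf T'$ is minimal whenever $\varphi^{-1}\mathfrak q=\mathfrak p$. If $X',Y'$ lie over $\mathfrak p$ and $[X',Y']=0$, then $[Y',X']=0$.*

*Proof.* Let $\Omega$ be the set of primes over $\mathfrak p$. Since $\varphi$ is finite, $\Omega$ is finite and there are no inclusions between distinct members.

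Every $\mathfrak q\in\operatorname{supp}X'$ contains $\varphi(\mathfrak p)$, by the torsion condition. It does not contain $\varphi(r)$ for any homogeneous $r\notin\mathfrak p$, since $\varphi(r)$ acts invertibly on $X'$. So $\operatorname{supp}X'\subseteq\Omega$.

The natural map $\bigoplus_{\mathfrak q\in\Omega}\Gamma_{\mathcal V(\mathfrak q)}X'\to X'$ therefore becomes invertible under every $\Gamma_{\mathfrak r}$. It is thus invertible, and $X'\cong\bigoplus_{\mathfrak q\in\Omega}\Gamma_{\mathfrak q}X'$. The same holds for $Y'$.

By (S2) and (S3), $[X',Y']=0$ if and only if $X'$ and $Y'$ have disjoint supports. This condition is symmetric. ∎

The next result is a cohomological counterpart of the quasi-finite descent theorem in [BCHS, §17].

**Proposition 3.3.** *Let $f\colon\mathsf T(G)\to\mathsf T(G')$ be restriction to a subgroup, or extension of scalars along a finite field extension. Suppose that $f$ kills no non-zero object of $\Gamma_{\mathfrak p}\mathsf T(G)$, and that $\Gamma_{\mathfrak q}\mathsf T(G')$ is minimal for all $\mathfrak q$ over $\mathfrak p$. Then $\Gamma_{\mathfrak p}\mathsf T(G)$ is minimal.*

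*Proof.* The functor $f$ preserves the unit, tensor products, coproducts and internal Homs. The map $R(G)\to R(G')$ is finite. For a subgroup this follows from $\operatorname{Ext}^*_{G'}(k,k)\cong\operatorname{Ext}^*_G(k,\operatorname{Coind}k)$ and finite generation.

Let $X\in\Gamma_{\mathfrak p}\mathsf T(G)$. Homogeneous elements outside $\mathfrak p$ act invertibly on $X$, and the mapping telescope of $X$ along each homogeneous element of $\mathfrak p$ is zero. Both properties pass to $fX$, so $fX$ lies over $\mathfrak p$.

Suppose that also $Y\in\Gamma_{\mathfrak p}\mathsf T(G)$, and that $[X,Y]=0$. Put $Z=[Y,X]$. Lemma 3.2 gives $fZ=[fY,fX]=0$. The object $Z\otimes Y$ lies in $\Gamma_{\mathfrak p}\mathsf T(G)$ and is killed by $f$, so it is zero. Hence $\operatorname{Hom}(Z,Z)=\operatorname{Hom}(Z\otimes Y,X)=0$, and $Z=0$. Apply Lemma 3.1. ∎

The following is the generic point method of [BIKP1].

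**Lemma 3.4.** *Let $\mathfrak p\ne R_+$. There are a field extension $K/k$ and a prime $\mathfrak m$ of $R(G_K)$ with $\dim R(G_K)/\mathfrak m\le1$ such that the following holds. Every $X\in\Gamma_{\mathfrak p}\mathsf T(G)$ is the restriction of scalars of an object $X'\in\Gamma_{\mathfrak m}\mathsf T(G_K)$ lying in the thick subcategory generated by $X_K$. Moreover, if $\Gamma_{\mathfrak m}\mathsf T(G_K)$ is minimal, so is $\Gamma_{\mathfrak p}\mathsf T(G)$.*

*Proof.* Choose $a_0,\dots,a_d\in R$ of equal positive degree giving a Noether normalisation of $R/\mathfrak p$. Put
$$K=k(t_1,\dots,t_d),\qquad b_i=a_i-t_ia_0\in R\otimes K=R(G_K).$$
The ratios $a_i/a_0$ are algebraically independent modulo $\mathfrak p$. So $t_i\mapsto a_i/a_0$ defines an $R$-algebra map $\psi\colon R\otimes K\to R_{\mathfrak p}$. Let $\mathfrak m=\psi^{-1}(\mathfrak pR_{\mathfrak p})$. It contains $\mathfrak p$ and the $b_i$, so $R(G_K)/\mathfrak m$ is finite over $K[a_0]$.

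Let $N$ be a $\mathfrak p$-local graded $R$-module. Up to a unit, $b_i$ acts on $N[t_1,\dots,t_d]$ as $t_i-a_i/a_0$. Hence each $b_i$ is injective modulo its predecessors, and the final quotient is $N$. Localising, the same holds for $N\otimes K$, and $R\otimes K$ acts on the quotient $N$ through $\psi$.

Let $X_K\to X'$ be obtained by successively taking the cones of $b_1,\dots,b_d$. For compact $C$ we have $\operatorname{Hom}^*(C_K,X_K)=\operatorname{Hom}^*(C,X)\otimes K$. The previous paragraph then gives
$$\operatorname{Hom}^*(C,X)\xrightarrow{\ \sim\ }\operatorname{Hom}^*(C_K,X').$$
Thus $X\cong X'{\downarrow}$. Since $K/k$ is separable, every simple $G_K$-module is a summand of an extended simple module, so the $C_K$ generate $\mathsf T(G_K)$. By (S1), $X'\in\Gamma_{\mathfrak m}\mathsf T(G_K)$.

Suppose this category is minimal, and let $X,Y\in\Gamma_{\mathfrak p}\mathsf T(G)$ be non-zero. Then $Y'\in\operatorname{Loc}^\otimes(X')$, so $Y'$ lies in the localising subcategory generated by the objects $(X\otimes C)_K$. Restricting scalars gives $Y\in\operatorname{Loc}^\otimes(X)$. ∎

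## 4. One odd dimension

**Proposition 4.1.** *Suppose that $kG=kL\oplus kL\,v$, where $L$ is a finite group scheme and $v$ is an odd primitive element commuting with $kL$. Then $\mathsf T(G)$ is stratified.*

The construction in Step 3 is in the spirit of Knörrer's work on matrix factorisations [Kn]. It is also suggested by the comparison of $k[t,\tau]/(t^p-\tau^2)$ with $k[t]/(t^p)$ in [BIKP3].

*Proof.* The element $z=v^2\in kL$ is central and primitive. A $G$-module is a pair of $kL$-modules $M_0,M_1$ with $kL$-maps $v\colon M_0\rightleftarrows M_1$ whose composites are $z$.

**Step 1: characteristic zero.** Here $kL$ is semisimple and $z=0$. Every module is the direct sum of a projective module and a semisimple module killed by $v$. For a simple $kL$-module $W$, the module $k$ is a summand of $W\otimes W^*$. So $\operatorname{StMod}G$ has no proper non-zero localising tensor ideal, which proves the claim.

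From now on, $k$ has odd characteristic $p$.

**Step 2: reduction to nilpotent $z$.** Let $q$ be a large power of $p$. Then $z^q$ is central and primitive, so $k\bar G=kG/(z^q)$ is a Hopf superalgebra of the same form. By Fitting's lemma it is a direct factor of the algebra $kG$. Thus $\mathsf T(\bar G)$ is a direct factor of $\mathsf T(G)$ containing $\mathbb 1$, and $R(\bar G)=R(G)$.

Assume $\mathsf T(\bar G)$ is stratified, and let $X,Y\in\Gamma_{\mathfrak p}\mathsf T(G)$ be non-zero. Choose compact $C,D$ with $H^*(X\otimes C)\neq0$ and $H^*(Y\otimes D)\neq0$. The components $\bar X,\bar Y$ of $X\otimes C$ and $Y\otimes D$ in $\mathsf T(\bar G)$ are then non-zero objects of $\Gamma_{\mathfrak p}\mathsf T(\bar G)$. So $[\bar X,\bar Y]\ne0$. This is a summand of $[X,Y]\otimes C^\vee\otimes D$, whence $[X,Y]\neq0$.

We may therefore assume that $z$ is nilpotent.

**Step 3: replacing the square root by a $p$-th root.** Put
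$$kL'=kL[t]/(t^p-z),$$
with $t$ central and primitive. Since $t^p-z$ is central and primitive, this is the group algebra of an ordinary finite group scheme $L'$.

For a $G$-module $M$, let $FM=M_0\oplus M_1^{\oplus(p-1)}$. Let $t$ act cyclically on these $p$ summands by
$$M_0\xrightarrow{v}M_1\xrightarrow{1}M_1\xrightarrow{1}\cdots\xrightarrow{1}M_1\xrightarrow{v}M_0 .$$
Then $t^p=z$, so $FM$ is a $kL'$-module.

For a $kL'$-module $N$, let $UN$ be the $G$-module with both components equal to $N$. Here $v$ acts as $t$ from even to odd, and as $t^{p-1}$ from odd to even.

There are natural isomorphisms
$$\operatorname{Hom}_{L'}(FM,N)\cong\operatorname{Hom}_G(M,UN),\qquad \operatorname{Hom}_{L'}(N,FM)\cong\operatorname{Hom}_G(\Pi UN,M).$$
The first restricts a map to the first two summands of $FM$. The second projects it to the first and last summands. In each case, compatibility with $t$ determines the other components.

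So $F$ and $U$ are exact and have exact left adjoints. They therefore preserve injectives, and induce an adjoint pair
$$F\colon\mathsf T(G)\rightleftarrows\mathsf T_0(L')\colon U.$$

The module $UFM$ is the direct sum of $p$ submodules, one for each pair of cyclically consecutive summands of $FM$. Explicitly,
$$UFM\cong M\oplus\Pi M\oplus(kG\otimes_{kL}M_1)^{\oplus(p-2)},$$
where $M_1$ is placed in even parity in the last term. That term is a natural summand of copies of
$$kG\otimes_{kL}\Pi M\cong M\otimes\Pi(kG\otimes_{kL}k).$$
Hence there is a finite dimensional $G$-module $Q$ such that, for every $Y\in\mathsf T(G)$,
$$Y\oplus\Pi Y\text{ is a summand of }UFY,\qquad UFY\text{ is a summand of }Y\otimes Q.\tag{4.1}$$

**Step 4: vanishing of internal Homs.** The elements $v$ and $t$ generate nilpotent Hopf ideals, with common quotient $kL/(z)$. Let $W$ be the sum of the simple $kL/(z)$-modules; it is self-dual. Then $\mathbb 1\otimes W$ generates $\mathsf T_0(L')$, and $\mathbb 1\otimes(W\oplus\Pi W)$ generates $\mathsf T(G)$.

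Since $v$ and $t$ are primitive and kill $W$, we have $F(X\otimes W)=FX\otimes W$. Therefore
$$\operatorname{Hom}^*(FX\otimes W,FY)\cong\operatorname{Hom}^*(X\otimes W,UFY).$$
Using both halves of (4.1), we obtain
$$[X,Y]=0\iff[FX,FY]=0.\tag{4.2}$$

**Step 5: supports.** As $Fk=k$, we have $F\mathbb 1\cong\mathbb 1$. So $F$ induces a ring map $\varphi\colon R(G)\to R(L')$. The adjunction isomorphism $H^*(N)\cong H^*(UN)$ is $R(G)$-linear, since both actions are given by precomposition. Taking $N=\mathbb 1$ and using finite generation shows that $\varphi$ is finite.

For $X\in\Gamma_{\mathfrak p}\mathsf T(G)$ there are $R(G)$-linear isomorphisms
$$\operatorname{Hom}^*(\mathbb 1\otimes W,FX)\cong H^*(F(X\otimes W))\cong H^*(UF(X\otimes W)).$$
By (4.1) the last module is $\mathfrak p$-local and $\mathfrak p$-torsion. So $FX$ lies over $\mathfrak p$.

Theorem 2.1, Lemma 3.2 and (4.2) now show that $[X,Y]=0$ implies $[Y,X]=0$ on $\Gamma_{\mathfrak p}\mathsf T(G)$. Lemma 3.1 completes the proof. ∎

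## 5. Detection on stabilisers of odd vectors

Let $G$ be arbitrary again. For $0\ne v\in V$, let $L\le G_0$ be the scheme-theoretic stabiliser of $v$. Then $v$ commutes with $kL$. The even primitive element $v^2$ commutes with $v$, so it lies in $\operatorname{Lie}L$. Hence
$$kG_v=kL\oplus kL\,v$$
defines a subgroup $G_v\le G$ of the kind treated in Proposition 4.1. For $v=0$, the symbol $G_v$ means the even subgroup $G_0$. In both cases $\mathsf T(G_v)$ is stratified.

### A Koszul functor

Let $\xi_1,\dots,\xi_n$ be the basis dual to $v_1,\dots,v_n$. Let $S=k[\xi_1,\dots,\xi_n]$ be the ordinary ring of polynomial functions on $V$, with $\deg\xi_i=1$. Let $A$ be the even-degree part of $S^{G_0}$. Then $A$ is finitely generated and $S$ is finite over $A$. The fibres of $\mathbb P(V)\to\operatorname{Proj}A$ are the $G_0$-orbits [DG, III §2].

Put $q_{ij}=\frac12(v_iv_j+v_jv_i)\in\operatorname{Lie}G_0$. On a $G_0$-equivariant graded $S$-module $N$, define
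$$\Theta(x)=\sum_{i,j}\xi_i\xi_j\,(q_{ij}x).$$
Let $\mathcal A$ be the category of bounded below equivariant graded $S$-modules on which $\Theta=0$. It is closed under subquotients.

We claim that $S\in\mathcal A$. In the ordinary tensor product of algebras $S\otimes kG$, the element $D=\sum\xi_l\otimes v_l$ commutes with $D^2=\sum\xi_i\xi_j\otimes q_{ij}$. Since $D$ is $G_0$-invariant, this says $\sum_l\Theta(\xi_l)\otimes v_l=0$. Thus the derivation $\Theta$ of $S$ is zero.

For $N\in\mathcal A$, give $N^m$ parity $m$ and define
$$\Phi(N)^m=\operatorname{Hom}_{kG_0}(kG,N^m),\qquad(d\phi)(a)=\sum_i\xi_i\,\phi(v_ia).$$
We check that $d\phi$ is $kG_0$-linear. For $h\in kG_0$, invariance of $D$ gives
$$\sum_i\xi_i\otimes v_ih=\sum_i(h_{(1)}\xi_i)\otimes h_{(2)}v_i,$$
so $(d\phi)(ha)=h\,(d\phi)(a)$. The map $d$ is even and $G$-linear. Finally,
$$(d^2\phi)(a)=\Theta(\phi(a))=0.\tag{5.1}$$
Since $kG$ is free over $kG_0$, this makes $\Phi$ an exact functor from $\mathcal A$ to bounded below complexes of $G$-modules. The complex $\Phi(S)$ is a version of the standard complex for relative Lie superalgebra cohomology; compare [BKN].

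**Lemma 5.1.** *The map $k\to\Phi(S)$ sending $1$ to the counit is a quasi-isomorphism.*

*Proof.* Let $F_r\subseteq kG$ be the left $kG_0$-span of the products of at most $r$ elements of $V$. Then $VF_r\subseteq F_{r+1}$ and $F_r/F_{r-1}\cong kG_0\otimes\Lambda^rV$.

For $w\ge0$, the maps in $\Phi(S)^m$ that vanish on $F_{w-m-1}$ form a subcomplex as $m$ varies. This filtration is finite in each degree. The associated graded complex is $S\otimes\Lambda V^*$, with differential $\sum_i\xi_i\otimes(\text{contraction with }v_i)$.

This is the Koszul complex on $\xi_1,\dots,\xi_n$. Its cohomology is $k$, represented by the counit. ∎

A homogeneous element $a\in A$ has even degree, so multiplication by $a$ gives a chain map $\Phi(N)\to\Sigma^{|a|}\Phi(N)$. Taking $N=S$ defines a homomorphism of graded rings
$$\rho\colon A\to R(G),$$
which commutes with field extension.

**Remark 5.2.** In characteristic zero, $kG_0$ is semisimple, so $\Phi(S)$ is an injective resolution of $k$. For finite dimensional $M$, the complex $\operatorname{Hom}_G(M,\Phi(S))=\operatorname{Hom}_{G_0}(M,S)$ is a finitely generated $A$-module with $A$-linear differential. This proves finite generation in that case. By parity, it also shows that $\operatorname{Ext}^m_{\operatorname{Mod}G}(k,k)=0$ for odd $m$.

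### The detection theorem

**Theorem 5.3.** *Let $\mathfrak p\in\operatorname{Spec}R(G)$ and $\mathfrak a=\rho^{-1}\mathfrak p$. Suppose that $\mathfrak a=A\cap I$, where $I\subseteq S$ is the ideal of the subspace $kv$ for some $v\in V$. If $X\in\Gamma_{\mathfrak p}\mathsf T(G)$ restricts to zero in $\mathsf T(G_v)$, then $X=0$.*

*Proof.* Fix a compact generator $C$, and put
$$h(N)=\operatorname{Hom}^*(C,X\otimes\Phi(N))\qquad(N\in\mathcal A).$$
This is a graded $A$-module, through the action of $A$ on $N$. A short exact sequence in $\mathcal A$ gives a short exact sequence of complexes of injectives. It therefore gives a long exact sequence of $A$-modules.

By Lemma 5.1, $h(S)=\operatorname{Hom}^*(C,X)$, with $A$ acting through $\rho$. This module is $\mathfrak a$-local and $\mathfrak a$-torsion. Suppose that $X\ne0$, so that $h(S)\ne0$.

**Step 1: cutting down.** Let $c=n$ if $v=0$, and $c=n-1$ otherwise. Then $\dim S/\mathfrak aS=n-c$. As $S$ is Cohen–Macaulay, prime avoidance gives a homogeneous $S$-regular sequence $a_1,\dots,a_c\in\mathfrak a$. Put $B_i=S/(a_1,\dots,a_i)$ and $B=B_c$.

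By induction and the long exact sequences, each $h(B_i)$ is $\mathfrak a$-local and $\mathfrak a$-torsion. It is also non-zero, because $a_i$ cannot act injectively on the non-zero torsion module $h(B_{i-1})$. Hence
$$h(B)_{\mathfrak a}=h(B)\ne0.\tag{5.2}$$

If $v=0$, then $B$ is finite dimensional. So $\Phi(B)$ is a bounded complex of modules coinduced from $G_0$. By (2.1), $X\otimes\Phi(B)=0$, contradicting (5.2).

From now on let $v\neq0$.

**Step 2: modules supported on the orbit.** Let $P\le G_0$ be the stabiliser of the line $kv$. It contains $L$ as the kernel of a character, so $P/L$ is diagonalisable. The orbit $G_0/P$ is a finite closed subscheme of $\mathbb P(V)$. Let $J\subseteq S$ be its homogeneous ideal.

*Claim: if $N\in\mathcal A$ is finitely generated and $JN=0$, then $h(N)_{\mathfrak a}=0$.*

Write $S/I=k[s]$, where $\xi_i\mapsto\xi_i(v)s$. Put $\bar N=N/IN$. It is a $P$-equivariant $k[s]$-module. The equation $\Theta=0$ on $N$ says that $s^2v^2$ acts as zero on $\bar N$.

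Consider the $G_0$-equivariant $S$-modules
$$N^\flat=\operatorname{Coind}_P^{G_0}\bar N,\qquad N^\sharp=\operatorname{Coind}_L^{G_0}\bar N\cong\operatorname{Coind}_P^{G_0}(\bar N\otimes k[P/L]).$$
The $S$-actions come from (2.1), and evaluation at $1$ is $S$-linear. Since $P/L$ is diagonalisable, $k$ is a summand of its coordinate ring $k[P/L]$. So $N^\flat$ is a summand of $N^\sharp$.

The natural map $N\to N^\flat$ is bijective in large degrees. Indeed, for $m\gg0$, the space $N^m$ consists of the global sections of the equivariant sheaf $\tilde N(m)$ on $G_0/P$, and $\bar N^m$ is its fibre at the base point. The global sections of an equivariant sheaf on $G_0/P$ are coinduced from that fibre; see [Ja, I.5].

The kernel and cokernel of $N\to N^\flat$ are thus concentrated in finitely many degrees. As $\mathfrak a\neq A_+$, they are killed by a homogeneous element of $A\setminus\mathfrak a$. It therefore suffices to show that $N^\sharp\in\mathcal A$ and $h(N^\sharp)=0$.

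Evaluation at $1$ gives an identification
$$\operatorname{Hom}_{kG_0}(kG,N^\sharp)=\operatorname{Hom}_{kL}(kG,\bar N).$$
Under it, the formula for $d$ becomes
$$(d\psi)(a)=\sum_i\xi_i(v)\,s\,\psi(v_ia)=s\,\psi(va).$$
Its square is zero, because $s^2v^2$ kills $\bar N$. By the first equality in (5.1), $\Theta=0$ on $N^\sharp$.

Now consider the complex of $G_v$-modules
$$\Psi=\operatorname{Hom}_{kL}(kG_v,\bar N),\qquad(d\chi)(b)=s\,\chi(vb).$$
The map $\psi\mapsto\big(a\mapsto(b\mapsto\psi(ba))\big)$ is an isomorphism of complexes $\Phi(N^\sharp)\cong\operatorname{Coind}_{G_v}^G\Psi$. By (2.1),
$$X\otimes\Phi(N^\sharp)\cong\operatorname{Coind}_{G_v}^G(X{\downarrow}_{G_v}\otimes\Psi).$$
This complex is contractible, because $X{\downarrow}_{G_v}$ is. The claim follows.

**Step 3: conclusion.** By the claim, $h(J^jB/J^{j+1}B)_{\mathfrak a}=0$ for all $j$.

The scheme $\operatorname{Proj}B$ is finite. So for $j\gg0$, the sheaf associated with $J^jB$ is supported on finitely many closed points outside the orbit $G_0/P$. That orbit is the whole fibre of $\mathbb P(V)\to\operatorname{Proj}A$ over $\mathfrak a$. Hence a homogeneous element of $A\setminus\mathfrak a$ kills $J^jB$, and $h(J^jB)_{\mathfrak a}=0$.

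The long exact sequences now give $h(B)_{\mathfrak a}=0$, contradicting (5.2). ∎

## 6. Proof of Theorem A, and consequences

*Proof of Theorem A.* Characteristic $2$ was settled in §2, so assume $\operatorname{char}k\neq2$. We show that each $\Gamma_{\mathfrak p}\mathsf T(G)$ is minimal. By Lemma 3.4 we may assume $\dim R/\mathfrak p\le1$.

Put $\mathfrak a=\rho^{-1}\mathfrak p$. Since $A/\mathfrak a$ embeds in $R/\mathfrak p$, either $\mathfrak a=A_+$ or $\mathfrak a$ is a closed point of $\operatorname{Proj}A$. In the first case let $K=k$. In the second, choose a finite extension $K/k$ such that all points of $\mathbb P(V_K)$ over $\mathfrak a$ are rational.

Every prime $\mathfrak q$ of $R(G_K)$ over $\mathfrak p$ now satisfies the hypothesis of Theorem 5.3 for some $v\in V_K$. So restriction to $(G_K)_v$ kills no non-zero object of $\Gamma_{\mathfrak q}\mathsf T(G_K)$. The category $\mathsf T((G_K)_v)$ is stratified, by Theorem 2.1 or Proposition 4.1. By Proposition 3.3, $\Gamma_{\mathfrak q}\mathsf T(G_K)$ is minimal.

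Extension of scalars kills no non-zero object, since $X$ is a summand of $X_K{\downarrow}$. A second application of Proposition 3.3 shows that $\Gamma_{\mathfrak p}\mathsf T(G)$ is minimal.

Thus $\mathsf T(G)$ is stratified, and (S4) classifies its localising tensor ideals. By §2, $\operatorname{StMod}G$ is the ideal corresponding to $\operatorname{Proj}R$. This gives the bijection between (2) and (3).

Finally, a subcategory as in (1) is closed under tensoring with every module, by the radical filtration. It contains a non-zero free module $M\otimes kG$, and hence all projectives. So these subcategories are exactly the preimages of the ideals in (2), as in [BIK2, Proposition 2.1]. ∎

**Corollary 6.1.** *Let $G$ be a finite supergroup scheme over a field $k$.*

1. *For all modules $M,N$, we have $\operatorname{supp}(M\otimes N)=\operatorname{supp}M\cap\operatorname{supp}N$.*
2. *Thick tensor ideals of $\operatorname{stmod}G$ correspond to specialisation closed subsets of $\operatorname{Proj}R(G)$. The Balmer spectrum of $\operatorname{stmod}G$ is $\operatorname{Proj}R(G)$.*
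3. *Every smashing tensor ideal of $\operatorname{StMod}G$ is generated by finite dimensional modules.*
4. *Suppose $\operatorname{char}k\ne2$. A module $M$ is projective if and only if $M_K$ is projective over $(G_K)_v$ for every field extension $K/k$ and every $v\in V_K$.*

*Proof.* Parts (1)–(3) are formal consequences of stratification and finite generation. The arguments are those of [BIK2, Theorems 11.1, 11.4 and 11.12], as in [BIKP1, §10]. The Balmer spectrum is then given by [Ba, Theorem 5.2].

For (4), let $X$ be the Tate resolution of a non-projective module, and choose $\mathfrak p\in\operatorname{supp}X$. Apply Lemma 3.4 and then Theorem 5.3 to $\Gamma_{\mathfrak p}X$, as in the proof above. This gives $K$, $v$ and an object of $\operatorname{Loc}^\otimes(X_K)$ whose restriction to $(G_K)_v$ is non-zero. So the restriction of $X_K$ is non-zero. The converse is clear. ∎

**Corollary 6.2.** *Let $k$ be algebraically closed of odd characteristic $p$. Let $\mathcal C$ be a finite symmetric tensor category with integer Frobenius–Perron dimensions, for example the finite dimensional modules over a finite dimensional triangular Hopf algebra. Then Theorem A and Corollary 6.1(1)–(3) hold with $\operatorname{Ind}\mathcal C$ in place of $\operatorname{Mod}G$.*

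*Proof.* Coulembier and Flake [CF, Theorem B] prove that every finite symmetric tensor category over $k$ admits a symmetric tensor functor to some $\operatorname{Ver}_{p^r}$. The image of $\mathcal C$ again has integer Frobenius–Perron dimensions [EGNO, §6.2].

The tensor subcategories of $\operatorname{Ver}_{p^r}$ are $\operatorname{Vec}$, $\operatorname{sVec}$, $\operatorname{Ver}_{p^m}$ and $\operatorname{Ver}^+_{p^m}$ with $m\le r$ [BEO, §4]. For $p^m\ge5$, the last two contain an object of irrational dimension $1+2\cos(2\pi/p^m)$. Also $\operatorname{Ver}_3=\operatorname{sVec}$. So the image lies in $\operatorname{sVec}$.

By Tannakian reconstruction [De, §8], there is a finite supergroup scheme $G$ with $\operatorname{mod}G=\mathcal C\oplus\Pi\mathcal C$. The cohomology rings agree, and $\mathsf L\mapsto\mathsf L\oplus\Pi\mathsf L$ matches the tensor ideals. ∎

## 7. Proof of Theorem B

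The fibrewise strategy comes from [BIKP5, BBIKP]; see also [Go]. We give an argument that does not need finite generation of cohomology over $\mathcal O$.

Let $\mathsf D(\mathcal G)$ be the derived category of all $\mathcal G$-modules. The complexes that are perfect over $\mathcal O$ are dualisable, and they are the compact objects of $\mathsf T(\mathcal G)$. Base change gives tensor functors
$$f_x\colon\mathsf T(\mathcal G)\to\mathsf T(\mathcal G_x).$$
Their right adjoints $g_x$ preserve coproducts and satisfy $g_x(f_xY\otimes Z)\cong Y\otimes g_xZ$ [BDS]. Define
$$\operatorname{Supp}X=\{(x,\mathfrak q):\mathfrak q\in\operatorname{supp}f_xX\}.$$

Let $K(x)$ be the Koszul complex on generators of the prime $x$, with trivial action. Let $k_x\in\mathsf T(\mathcal G)$ be the image of $K(x)\otimes\mathcal O_x$ under the coproduct preserving tensor functor $\mathsf D(\mathcal O)\to\mathsf T(\mathcal G)$.

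**Step 1: an ideal is determined by its support.** Let $\iota\colon\mathsf D(\mathcal G)\to\mathsf T(\mathcal G)$ be the restricted Yoneda functor. It is exact, and $g_x\mathbb 1=\iota\kappa(x)$ by adjunction.

Each compact $C$ has a resolution by finitely generated projective modules. So $\operatorname{Hom}_{\mathsf D(\mathcal G)}(C,-)$ commutes with localisation at $x$ on bounded complexes. This gives $k_x\cong\iota(K(x)\otimes\mathcal O_x)$.

The complex $K(x)\otimes\mathcal O_x$ has finite length cohomology over $\mathcal O_x$. Hence $k_x$ lies in the thick subcategory generated by $g_x\mathbb 1$.

The complexes $K(x)\otimes\mathcal O_x$ generate $\mathsf D(\mathcal O)$ as a localising subcategory [Ne]. So $\mathbb 1$ lies in the localising subcategory generated by the $g_x\mathbb 1$. Tensoring with $X$, we get
$$X\in\operatorname{Loc}(g_xf_xX:x\in\operatorname{Spec}\mathcal O).\tag{7.1}$$

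Let $\mathsf L$ be a localising tensor ideal, and suppose that $\operatorname{Supp}X\subseteq\bigcup_{Y\in\mathsf L}\operatorname{Supp}Y$. Theorem A gives $f_xX\in\operatorname{Loc}^\otimes(f_x\mathsf L)$. The projection formula then gives $g_xf_xX\in\mathsf L$. By (7.1), $X\in\mathsf L$.

The objects supported in a given subset form a localising tensor ideal. It remains to realise each single point as a support.

**Step 2: realising hypersurfaces.** Fix $x$, and write $K=K(x)$ and $\kappa=\kappa(x)$. Let $\zeta\in R(\mathcal G_x)$ be homogeneous. We construct a compact object $Z_\zeta$ with $\operatorname{supp}f_xZ_\zeta=\mathcal V(\zeta)$.

Put $\mathcal O_j=\mathcal O_x/x^j\mathcal O_x$, and write $H^*(\mathcal G,-)=\operatorname{Ext}^*_{\operatorname{Mod}\mathcal G}(\mathcal O,-)$. A class $\eta\in H^d(\mathcal G,\mathcal O_j)$ of even degree lifts to $H^d(\mathcal G,\mathcal O_{j+1})$ exactly when its coboundary
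$$\delta\eta\in H^{d+1}(\mathcal G_x,\kappa)\otimes_\kappa\big(x^j\mathcal O_x/x^{j+1}\mathcal O_x\big)$$
vanishes.

If $\operatorname{char}\kappa=0$, this group is zero by Remark 5.2. Suppose $\operatorname{char}\kappa=p$. The cobar complex shows that $\delta$ is a derivation, so $\delta(\eta^p)=p\eta^{p-1}\delta\eta=0$. In either case, for each $j$ some power $\zeta^N$ lifts to $H^*(\mathcal G,\mathcal O_j)$.

Since $K_x=K\otimes\mathcal O_x$ has finite length cohomology, it equals its local cohomology. That is,
$$\operatorname{colim}_j\operatorname{Hom}_{\mathsf D(\mathcal O_x)}(\mathcal O_j,K_x)=H^0(K_x).$$
So the unit $\mathcal O_x\to K_x$ factors through some $\mathcal O_j$. Hence a power $\zeta^N$ lifts to $H^*(\mathcal G,K_x)$.

Clearing denominators gives $\eta\colon\mathcal O\to\Sigma^dK$ whose image in $H^d(\mathcal G_x,\kappa)$ is $\lambda\zeta^N$, with $\lambda\in\kappa^\times$. Let $Z_\zeta$ be the cone of
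$$K\xrightarrow{\eta\otimes1}\Sigma^dK\otimes K\xrightarrow{\text{multiplication}}\Sigma^dK .$$

The complex $f_xK$ is an exterior algebra with zero differential and trivial action. On $H^*(f_xK)$, the displayed map is multiplication by $\lambda\zeta^N$ plus terms of positive exterior degree. So it is invertible after localising at $\mathfrak q$ exactly when $\zeta\notin\mathfrak q$. As $f_xZ_\zeta$ lies in the thick subcategory generated by $\mathbb 1$, its support is $\mathcal V(\zeta)$.

**Step 3: realising points.** Let $\mathfrak q\in\operatorname{Spec}R(\mathcal G_x)$ have homogeneous generators $\zeta_1,\dots,\zeta_m$. Localise away from the tensor ideal generated by the compact objects $Z_\zeta$ with $\zeta\notin\mathfrak q$. This gives a triangle $e\to\mathbb 1\to e'$, where $e$ lies in that ideal and $e'\otimes Z_\zeta=0$ for all $\zeta\notin\mathfrak q$.

We have $\mathfrak q\notin\operatorname{supp}f_xe$, so $\mathfrak q\in\operatorname{supp}f_xe'$. The tensor product formula holds in the stratified category $\mathsf T(\mathcal G_x)$. It shows that every prime in $\operatorname{supp}f_xe'$ is contained in $\mathfrak q$.

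Finally, $f_yk_x=0$ for $y\neq x$, while $f_xk_x$ has full support. Therefore
$$\operatorname{Supp}\big(k_x\otimes Z_{\zeta_1}\otimes\dots\otimes Z_{\zeta_m}\otimes e'\big)=\{(x,\mathfrak q)\}.$$
This proves Theorem B. ∎
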